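\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1in]{geometry}
\renewcommand{\P}{\mathrm{P}}
\newcommand{\E}{\mathrm{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\e}{\epsilon}
\newcommand{\cF}{\mathscr{F}}
\newcommand{\cH}{\mathscr{H}}
\newcommand{\cC}{\mathscr{C}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\cN}{\mathscr{N}}
\newcommand{\cT}{\mathscr{T}}
\newcommand{\sT}{\mathsf{T}}
\newcommand{\Ka}{\mathrm{K}_\alpha}
\DeclareMathOperator{\Cp}{Cap}
\DeclareMathOperator{\Osc}{Osc}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{\bf Exact asymptotics of hitting probabilities for systems of non-linear stochastic heat equations in spatial dimension $k\ge1$}
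\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $u$ solve a system of $d$ stochastic heat equations on $\R^k$ with Lipschitz coefficients and bounded elliptic multiplicative noise, white in time and with Riesz covariance of exponent $\beta$ in space. Put $Q=(4+2k)/(2-\beta)$. For $d\ge Q$, we determine the probability that $u$ hits a compact set $A$ up to an error $o(\Cp_{d-Q}(A))$, uniformly over all sets of small capacity in a bounded region. When $d=Q$, the main term is an explicit integral against the logarithmic equilibrium measure of $A$. When $d>Q$, it is given by a capacity built from a Gaussian tangent field. This capacity is comparable to Riesz capacity, but is not a multiple of it. For smooth coefficients, the polar sets are exactly the sets of zero capacity.
\end{abstract}

\section{Introduction and main results}

Let $u$ be the $\R^d$-valued mild solution of
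\begin{equation}\label{spde}
\partial_tu=\tfrac12\Delta u+\sigma(u)\dot F+b(u),\qquad u(0,\cdot)=0,\qquad t\ge0,\ x\in\R^k.
\end{equation}
The $d$ components of $\dot F$ are independent centered Gaussian noises with covariance $\delta(t-t')\|x-x'\|^{-\beta}$, where $0<\beta<2\wedge k$. Fix a compact rectangle $D=I\times J\subset(0,\infty)\times\R^k$ with non-empty interior, and set
\[
\Pi(A)=\P\{u(D)\cap A\ne\varnothing\},\qquad H=\frac{2-\beta}2,\qquad Q=\frac{k+2}H,\qquad \alpha=d-Q.
\]

For smooth elliptic coefficients, {\sc Dalang, Khoshnevisan and Nualart} \cite[Theorem 1.2]{DKN} proved that, for every $\eta>0$ and all compact $A\subset[-M,M]^d$,
\begin{equation}\label{old}
c\,\Cp_{\alpha+\eta}(A)\le\Pi(A)\le C\,\cH_{\alpha-\eta}(A),
\end{equation}
where $\cH_\cdot$ denotes Hausdorff measure. {\sc Dalang and Pu} \cite{DP} removed $\eta$ from the lower bound. {\sc Dalang, D.~Nualart and Pu} \cite{DNP} removed it from the corresponding upper bound for the equation on the line. In the critical dimension, {\sc Dalang, Mueller and Xiao} proved that points are polar for linear systems \cite{DMX}, and that almost all points are polar for non-linear systems with space-time white noise \cite{DMX2}. An upper bound by capacity is known for the Brownian sheet \cite{KS}; see \cite{HLX} for the situation of other Gaussian fields, and \cite{CC} for loop soups and SLE.

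If $d<Q$, then \eqref{old} shows that $\Pi(A)$ is bounded away from zero for $A\neq\varnothing$. We therefore assume throughout that $d\ge Q$. Our aim is to replace the two bounds in \eqref{old} by one asymptotic formula, with the exact constant, valid whenever the hitting probability is small and whatever the shape of $A$. The Brownian prototypes of such a formula are due to {\sc Spitzer} \cite{S58,S64}.

Fix $M>0$ and put $\mathbb B=(-M-1,M+1)^d$. Let $\Ka(r)=r^{-\alpha}$ if $\alpha>0$, and $\mathrm K_0(r)=\log(N_0/r)$, where $N_0\ge3\operatorname{diam}\mathbb B$. A measure $\mu$ has mass $|\mu|$, potential $U\mu(y)=\int\Ka(\|y-y'\|)\mu(dy')$ and energy $I_\alpha(\mu)=\int U\mu\,d\mu$. The capacity $\Cp(A)=\Cp_\alpha(A)$ is the reciprocal of the infimum of $I_\alpha$ over probability measures with compact support in $A$. If $A$ is compact and $\Cp(A)>0$, its equilibrium measure $e_A$ is $\Cp(A)$ times the unique minimizer.

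We use the following hypotheses. Those of \cite{DKN} are {\bf P1} and {\bf P2}.
\begin{itemize}
\item[{\bf P1}] $\sigma$ is bounded, and $\sigma$, $b$ are smooth with bounded derivatives of every positive order.
\item[{\bf P1$'$}] $\sigma$ is bounded, and $\sigma$, $b$ are Lipschitz.
\item[{\bf P2}] The $d\times d$ matrices $\sigma(y)$ are invertible, with uniformly bounded inverses.
\end{itemize}
Write $z=(t,x)$ and $|z|=|t|^{1/2}+\|x\|$. Under {\bf P1$'$} and {\bf P2}, $u(z)$ has a continuous density $p_z$, bounded uniformly in $z\in D$ (Proposition \ref{one}). Hence
\[
G(y)=\int_Dp_z(y)\,dz
\]
is bounded and continuous.

Let $X=\{X(z),\,z\in\R^{1+k}\}$ be the continuous centered Gaussian field with $d$ i.i.d.\ components, $X(0)=0$, and $\E[(X_1(z)-X_1(z'))^2]=v(z-z')$, where
\begin{equation}\label{vario}
v(t,x)=\frac{2}{(2-\beta)(k-\beta)}\,\E\,\bigl\|x+|t|^{1/2}Z\bigr\|^{2-\beta}
\end{equation}
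and $Z$ is standard normal in $\R^k$. This is the analogue of the stationary pinned string of \cite{MT}. If $d=Q$, define
\[
\kappa=\frac2H\int_{\R^k}(2\pi v(1,x))^{-d/2}\,dx.
\]
If $d>Q$, define, for bounded open sets $O$ and compact sets $A$,
\begin{equation}\label{newcap}
\sT_O(y)=\int_{\R^{1+k}}\1_O(y+X(z))\,dz,\qquad
\cC(O)=\int_O\E\Bigl[\frac1{\sT_O(y)}\Bigr]dy,\qquad
\cC(A)=\inf_{O\supset A}\cC(O),
\end{equation}
and put $\cC_y(A)=|\det\sigma(y)|\,\cC(\sigma(y)^{-1}A)$.

\begin{thm}\label{main}
Assume {\bf P1$'$} and {\bf P2}. The following statements hold uniformly over compact sets $A\subset[-M,M]^d$.
\begin{itemize}
\item[\rm(a)] $\Pi(A)\le C\Cp(A)$.
\item[\rm(b)] If $d=Q$, then as $\Cp(A)\downarrow0$,
\begin{equation}\label{crit}
\Pi(A)=\frac1\kappa\int G(y)\,|\det\sigma(y)|\,e_A(dy)+o(\Cp(A)).
\end{equation}
\item[\rm(c)] If $d>Q$, then as $\delta\downarrow0$, uniformly over $y$ and $A\subset B(y,\delta)$,
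\begin{equation}\label{local}
\Pi(A)=G(y)\,\cC_y(A)+o(\Cp(A)).
\end{equation}
For sets of any diameter, as $\Cp(A)\downarrow0$ and with $\delta=\Cp(A)^{1/(2\alpha)}$,
\begin{equation}\label{global}
\Pi(A)=\delta^{-d}\int_{\R^d}G(y)\,\cC_y\bigl(A\cap(y+[0,\delta]^d)\bigr)\,dy+o(\Cp(A)).
\end{equation}
\end{itemize}
\end{thm}

\begin{cor}\label{c1}
Assume {\bf P1} and {\bf P2}. Then $c\Cp(A)\le\Pi(A)\le C\Cp(A)$ for compact $A\subset[-M,M]^d$. In particular, points are polar when $d=Q$. For non-polar sets, the ratio of $\Pi(A)$ to the main term tends to $1$ uniformly in each of \eqref{crit}--\eqref{global}.
\end{cor}

\begin{cor}\label{c2}
Assume {\bf P1$'$} and {\bf P2}. Let $y\in\R^d$, and let $A$ be compact with positive capacity. As $r\downarrow0$,
\begin{align*}
r^{-\alpha}\,\Pi(y+rA)&\to G(y)\,\cC_y(A)&&\text{if }d>Q,\\
\log(1/r)\,\Pi(y+rA)&\to\kappa^{-1}G(y)\,|\det\sigma(y)|&&\text{if }d=Q.
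\end{align*}
\end{cor}

Above the critical dimension, Riesz capacity cannot replace $\cC$ in these formulas.

\begin{prop}\label{notriesz}
Let $d>Q$. On compact sets, $c\Cp\le\cC\le C\Cp$, but $\cC$ is not a constant multiple of $\Cp$.
\end{prop}

These results come from a theorem on occupation integrals. For open $O\subset\mathbb B$, let $\cK_\lambda(O)$ be the set of bounded Borel functions $f\ge0$ that vanish off $O$ and satisfy $Uf\le\lambda$ on $\R^d$. Such functions satisfy $\|f\|_1\le\lambda\Cp(O)$. Put
\[
L_f=\int_Df(u(z))\,dz.
\]
For $d=Q$, set $\kappa_y=\kappa/|\det\sigma(y)|$. For $d>Q$, set $\varphi(x)=(1-e^{-x})/x$, $\varphi(0)=1$, and
\[
\Psi(f)=\int f(y)\,\E\,\varphi\Bigl(\int_{\R^{1+k}}f(y+X(z))\,dz\Bigr)dy.
\]

\begin{thm}\label{tech}
Assume {\bf P1$'$} and {\bf P2}. Let $O$ range over the non-empty open subsets of $\mathbb B$, and write $\e=\Cp(O)$. All error terms are uniform once $\lambda,\tau>0$ are fixed.
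\begin{itemize}
\item[\rm(a)] $\Pi(O)\le C\e$. Moreover, for each $\eta>0$ there are $\lambda,\e_0>0$ such that, if $\e\le\e_0$, some $f\in\cK_\lambda(O)$ satisfies
$\P\{u(D)\cap O\ne\varnothing,\ L_f<1\}\le\eta\e$.
\item[\rm(b)] Let $d>Q$, and let $O$ be a finite union of open sets $O_i$ at mutual distances at least $\rho\in(0,1]$. Then $\Pi(O)=\sum_i\Pi(O_i)+o(\e)$ as $\e\rho^{-\alpha}\to0$.
\item[\rm(c)] Let $d>Q$, $O\subset B(y,\delta)$ and $f\in\cK_\lambda(O)$. As $\delta\to0$,
\[
\E[1-e^{-L_f}]=G(y)\,|\det\sigma(y)|\,\Psi\bigl(f(\sigma(y)\,\cdot)\bigr)+o(\e).
\]
\item[\rm(d)] Let $d=Q$, and let $f_0,f\in\cK_\lambda(O)$ satisfy $\int(f_0+f)|Uf-1|\le\lambda\e^2$. As $\e\to0$,
\begin{align*}
\E[1-e^{-\tau L_f}]&=\int\frac{\tau f(y)G(y)}{1+\tau\kappa_y}\,dy+o(\e),\\
\E[(1\wedge L_{f_0})e^{-\tau L_f}]&\le\int\frac{f_0(y)G(y)}{1+\tau\kappa_y}\,dy+o(\e).
\end{align*}
\end{itemize}
\end{thm}

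Section \ref{s3} contains the density estimates, which use It\^o's formula in place of Malliavin calculus. Parts (a) and (b) are proved in Section \ref{s4}, and parts (c) and (d) in Section \ref{s5}. The central step is (a): at the first hitting point, the solution is regular at enough scales to return to the target many times.

\begin{remark}
(a) We obtain no rate for the error terms. Under {\bf P1$'$} alone, we do not prove that $G$ is everywhere positive.

(b) Several ingredients have well-known antecedents. Definition \eqref{newcap} is a harmonic mean formula in the sense of \cite{A,BHS}, like Berman's expression for Pickands' constant \cite{B}. Capacities on trees come from \cite{Ly,PP}. Freezing coefficients to study densities is the idea of the parametrix method; see also \cite{KH,FP}. The use of bump functions to prove local nondeterminism goes back to \cite{Pi}. The exponential law behind Theorem \ref{tech}(d) is analogous to that of \cite{KR}.
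\end{remark}

\section{Proof of Theorem \ref{main} and its consequences (assuming Theorem \ref{tech})}

We recall some classical facts \cite{L}. For compact $A$ of positive capacity, $Ue_A\le1$ on the support of $e_A$, and $Ue_A\ge1$ on $A$ outside a set of zero capacity. If compact sets decrease to $A$, their capacities converge to $\Cp(A)$; when $\Cp(A)>0$, their equilibrium measures converge weakly to $e_A$. Also, comparison with the nearest point of the support gives
\begin{equation}\label{maxp}
\sup_{\R^d}U\mu\le2^\alpha\sup_{\operatorname{supp}\mu}U\mu+|\mu|.
\end{equation}
Since $u(D)$ is compact, $\Pi(O)\downarrow\Pi(A)$ as a neighborhood $O$ shrinks to $A$. Thus Theorem \ref{main}(a) follows from Theorem \ref{tech}(a).

\begin{lem}\label{qadd}
Let $\alpha>0$. If finitely many Borel subsets $A_i$ of $A$ are at mutual distances at least $\rho$, and $\Cp(A)\le\rho^\alpha/2$, then $\sum_i\Cp(A_i)\le2\Cp(A)$.
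\end{lem}

\begin{proof}
We may take the $A_i$ compact and of positive capacity. For $\mu=\sum e_{A_i}$, we have $|\mu|^2/\Cp(A)\le I_\alpha(\mu)\le|\mu|+\rho^{-\alpha}|\mu|^2$.
\end{proof}

\subsection{Proof of Theorem \ref{main}(b)}

Let $\e=\Cp(A)$ be small, and put $\Phi(y)=G(y)/\kappa_y$. Choose open sets $O\supset A$ and $O'\supset\bar O$ such that
\[
\Cp(O')\le2\e,\qquad\Pi(O')\le\Pi(A)+\e^2,\qquad\Bigl|\int\Phi\,d(e_{\bar O}-e_A)\Bigr|<\e^2.
\]
Fix $\eta>0$, and take $f_0\in\cK_\lambda(O)$ from Theorem \ref{tech}(a). Let $f$ be a mollification of $e_{\bar O}$ supported in $O'$. By \eqref{maxp}, $Uf\le1+2\e$. As the mollifier shrinks, lower semicontinuity gives
\[
\liminf\int f(Uf-1)\ge0,\qquad\liminf\int f_0(Uf-1)\ge0.
\]
So we can arrange that $\int(f_0+f)|Uf-1|\le C_\lambda\e^2$ and $|\int\Phi f-\int\Phi\,de_A|\le\e^2$. Now
\[
\E[1-e^{-\tau L_f}]-\e^2\le\Pi(A)\le\E[1-e^{-\tau L_f}]+\E[(1\wedge L_{f_0})e^{-\tau L_f}]+2\eta\e.
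\]
Theorem \ref{tech}(d), applied in $O'$, yields
\[
\Bigl|\Pi(A)-\int\Phi\,de_A\Bigr|\le\bigl(2\eta+C_\lambda/\tau+o(1)\bigr)\e.
\]
Let $\e\to0$, then $\tau\to\infty$, then $\eta\to0$.\hfill$\Box$

\subsection{Proof of Theorem \ref{main}(c)}

Multiply the function in Theorem \ref{tech}(a) by a large constant. This gives numbers $\eta_\lambda\to0$ (as $\lambda\to\infty$) such that, when $\Cp(O)$ is small depending on $\lambda$,
\begin{equation}\label{supf}
0\le\Pi(O)-\sup_{f\in\cK_\lambda(O)}\E[1-e^{-L_f}]\le\eta_\lambda\Cp(O).
\end{equation}

We first apply this to the equation with $\sigma=I_d$ and $b=0$, for which $G(0)>0$. For any bounded open $O$, put $\Psi^\lambda(O)=\sup_{\cK_\lambda(O)}\Psi$. The map $f\mapsto f_r=r^{-Q}f(\cdot/r)$ takes $\cK_\lambda(O)$ onto $\cK_\lambda(rO)$, and $\Psi(f_r)=r^\alpha\Psi(f)$ by the scaling of $X$. By Theorem \ref{tech}(c),
\[
G(0)\Psi(f)=\lim_{r\to0}r^{-\alpha}\E[1-e^{-L_{f_r}}].
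\]
Hence $\Psi$ is increasing in $f$, and
\[
\sup_\lambda\Psi^\lambda(O)=\lim_{\tau\to\infty}\Psi(\tau\1_O)=\cC(O).
\]
In particular, $\cC$ is monotone. Apply \eqref{supf} to $rO$ with two values $\lambda,\lambda'$. Letting $r\to0$ and then $\lambda'\to\infty$, we obtain
\begin{equation}\label{trunc}
0\le\cC(O)-\Psi^\lambda(O)\le C\eta_\lambda\Cp(O).
\end{equation}

Return to the general equation, with $O\subset B(y,\delta)$. The functions $f(\sigma(y)\,\cdot)$, $f\in\cK_\lambda(O)$, form a class lying between $\cK_{c\lambda}(\sigma(y)^{-1}O)$ and $\cK_{C\lambda}(\sigma(y)^{-1}O)$. Combine \eqref{supf}, Theorem \ref{tech}(c) and \eqref{trunc}, letting $\delta\to0$ and then $\lambda\to\infty$. This proves \eqref{local} uniformly for open sets. Shrinking $O$ to $A$ proves it for compact sets.

For \eqref{global}, put $\e=\Cp(A)$, so that $\e\delta^{-\alpha}=\e^{1/2}\to0$. Cut $A$ into compact pieces $A_i$ by a uniformly shifted grid of mesh $\delta$. Lemma \ref{qadd}, applied to each of the $2^d$ parity classes of cubes, gives $\sum\Cp(A_i)\le C\e$. By \eqref{local}, the average of $\sum\Pi(A_i)$ over the shift equals the main term of \eqref{global} up to $o(\e)$. Since $\Pi(A)\le\sum\Pi(A_i)$, it remains to bound this average by $\Pi(A)+o(\e)$.

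Fix $n$. Let $A_i'$ and $A_i''$ be the parts of $A_i$ at distance at least, respectively at most, $\delta/n$ from the grid hyperplanes. Theorem \ref{tech}(b), applied to shrinking neighborhoods, gives $\sum\Pi(A_i')\le\Pi(A)+o(\e)$.

Next, tile $\R^d$ by fixed cubes $q$ of side $\delta/n$. Again $\sum_q\Pi(A\cap q)\le C\sum_q\Cp(A\cap q)\le C\e$. Each $q$ meets at most $2^d$ of the $A_i''$, and meets their union with probability at most $C/n$. The average of $\sum\Pi(A_i'')$ is therefore at most $C\e/n$. Let $\e\to0$ and then $n\to\infty$.\hfill$\Box$

\subsection{Proof of Corollaries \ref{c1}, \ref{c2} and Proposition \ref{notriesz}}

Under {\bf P1} and {\bf P2}, the main theorem of \cite{DP} states that $\Pi(A)\ge c\Cp(A)$ for compact $A\subset[-M,M]^d$. With Theorem \ref{main}, this gives Corollary \ref{c1}. Corollary \ref{c2} follows from \eqref{crit} and \eqref{local}, because $\cC$ and $\Cp$ are homogeneous of degree $\alpha$ if $\alpha>0$, while $\Cp_0(rA)\sim1/\log(1/r)$. The two corollaries, applied to the linear equation, show that $\cC\asymp\Cp$.

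To finish, we construct two sets with equal Riesz capacities and different values of $\cC$. Let $\mathbf e$ be a unit vector and $A=\{y:\|y\|=1,\ \|y-\mathbf e\|\ge\theta\}$. Since $0<\alpha<d-2$, the kernel is strictly superharmonic, so the uniform law on the unit sphere has energy less than $1$. For small $\theta$, therefore, $Ue_A(0)=\Cp(A)>1$. Let $B$ be a closed ball about $0$, of radius at most $\theta/10$, on which $Ue_A>1$. Every probability measure $\mu$ of finite energy on $A\cup B$ satisfies
\[
1\le\Bigl(\int Ue_A\,d\mu\Bigr)^2\le\Cp(A)\,I_\alpha(\mu).
\]
Thus $\Cp(A\cup B)=\Cp(A)$.

For disjoint bounded open sets $O,O'$, put $\sT=\sT_O+\sT_{O'}$, which is a.s.\ finite. Expand $\sT_{O'}$ as an integral over $z$, and replace $(y,X)$ by $(y+X(z),X(z+\cdot)-X(z))$. This substitution preserves $dy\otimes\P$, and gives
\[
\int_O\E\Bigl[\frac{\sT_{O'}}{\sT_O\sT}\Bigr]dy=\int_{O'}\E\Bigl[\frac{\1_{\{\sT_O>0\}}}{\sT}\Bigr]dy,
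\quad\text{so}\quad
\cC(O\cup O')-\cC(O)=\int_{O'}\E\Bigl[\frac{\1_{\{\sT_O=0\}}}{\sT_{O'}}\Bigr]dy.
\]
Take $O'$ to be the interior of $B$, and let $O$ shrink to $A$. We get $\cC(A\cup B)>\cC(A)$, provided that $X$ avoids the $\theta/5$-neighborhood $A^*$ of $A$ with positive probability.

Cover $\{\frac12\le|z|\le1\}$ by $Cr^{-Q-\alpha/2}$ equal parabolic cubes. The probability that $X$ oscillates by more than $r$ on one of them decays faster than any power of $r$. So $X$ hits a given ball of radius $r$ on this annulus with probability at most $Cr^{\alpha/2}$. By scaling, summation over large annuli and continuity, $X$ avoids $B(-R\mathbf e,2)$ with probability at least $3/4$ when $R$ is large.

Choose $\rho$ such that $\sup_{|z|\le\rho}\|X(z)\|<\theta/4$ with probability at least $3/4$. Let $0\le\psi\le1$ be smooth and supported in $\{|z|\le\rho\}$, with $\psi(0)=1$. On the intersection of the two events, $X+R(1-\psi)\mathbf e$ avoids $A^*$. By \eqref{repro} and the Cameron--Martin theorem, its law is equivalent to that of $X$.\hfill$\Box$

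\section{Gaussian bounds for the multivariate densities}\label{s3}

\subsection{The stopped equation}

Fix a compact rectangle $D^*\subset(0,T]\times\R^k$ containing $D$ in its interior. Let $S$ be the heat kernel of $\frac12\Delta$, and put $S_z(r,x')=S(t-r,x-x')\1_{\{r<t\}}$. Write
\[
\|\phi\|_\cH^2=\iint\phi(x)\cdot\phi(x')\,\|x-x'\|^{-\beta}\,dx\,dx'.
\]
Let $g_\Gamma$ be the centered Gaussian density with covariance $\Gamma$. We identify symmetric matrices with quadratic forms. The filtration $(\cF_t)$ of the noise satisfies the usual conditions.

Put $\gamma=\frac12\min(H,1-H)$. For a continuous field $w$ that vanishes for $t\le0$, define
\[
N_w(t)=\sup\Bigl\{\frac{\|w(z')-w(z'')\|}{(1+\|x'\|)\,|z'-z''|^\gamma}:\ t',t''\le t,\ 0<|z'-z''|\le1\Bigr\}.
\]
Define $N_w'$ in the same way, with exponent $3\gamma/2$. If $N'_w(T)<\infty$, then $N_w$ is continuous on $[0,T]$. For large $\Lambda$, let $T_\Lambda=T\wedge\inf\{t:N_u(t)>\Lambda\}$, let $\Sigma(r,x)=\sigma(u(r\wedge T_\Lambda,x))$, and set
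\[
u_\Lambda(z)=\int_0^t\!\!\int S_z\,\Sigma\,dF+\int_0^{t\wedge T_\Lambda}\!\!\int S_z\,b(u)\,dx'dr.
\]
Then $u_\Lambda=u$ up to time $T_\Lambda$. The drift coefficient is bounded by $C\Lambda(1+\|x'\|)$, and
\begin{equation}\label{hold}
\|\Sigma(z)-\Sigma(z')\|\le C\Lambda(1+\|x\|)\,|z-z'|^\gamma.
\end{equation}
\emph{Constants do not depend on $\Lambda$ unless this is indicated.}

All moments of $u$ are bounded on $[0,T]\times\R^k$ \cite{D}. For $w=u$ or $w=u_\Lambda$, Burkholder's inequality and Lemma \ref{kern} give $\|w(z)-w(z')\|_{L^p}\le C_p|z-z'|^H$. Apply Kolmogorov's criterion on unit boxes, and sum with the weights $(1+\|x\|)^{-p}$. This gives, for all $p$,
\begin{equation}\label{Nmom}
\E[N_w'(T)^p]\le C_p,\qquad\P\{T_\Lambda<T\}\le C_p\Lambda^{-p}.
\end{equation}

For $w=u_\Lambda$, let $w^s(z)$ be obtained by restricting both integrals to $r\le s$. The field $w^s$ is $\cF_s$-measurable. It equals $w$ up to time $s$, and solves the homogeneous heat equation afterwards.

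\subsection{Conditional densities}

\begin{lem}\label{ito}
Let $Y$ be a continuous $\R^n$-valued semimartingale on $[s_0,s_1]$ with drift $b_s\,ds$. Let $\Gamma^0_s\ge0$ be deterministic, continuous and non-increasing. Let $\Gamma_s\ge\Gamma_s^0$ be adapted, right-continuous and of finite variation, with $\Gamma_{s_1}=0$ and $\Gamma:=\Gamma_{s_0}$ invertible. Suppose that a deterministic measure $\nu$ on $(s_0,s_1]$, of mass $\eta<\infty$, satisfies, for all $\zeta$,
\begin{equation}\label{hyp}
|d\Gamma_s(\zeta)+d\langle\zeta\cdot Y\rangle_s|\le\Gamma^0_s(\zeta)\,\nu(ds),\qquad|\zeta\cdot b_s|\,ds\le\Gamma_s^0(\zeta)^{1/2}\,\nu(ds).
\end{equation}
Given $\cF_{s_0}$, the vector $Y_{s_1}-Y_{s_0}$ has a density that is at most $e^{C_n\eta}g_{(1+2\eta)\Gamma}$. If $\eta\le1/4$, this density is at least $e^{-C_n\eta}g_{(1-2\eta)\Gamma}$.
\end{lem}

\begin{proof}
For $\delta>0$ and $y\in\R^n$, put
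\[
\Gamma^\pm_s=\delta I+\Gamma_s\pm2\int_{(s,s_1]}\Gamma_r^0\,\nu(dr),\qquad W_s^\pm=g_{\Gamma_s^\pm}(y-Y_s),\qquad\xi=(\Gamma_s^\pm)^{-1}(y-Y_s).
\]
Then $\Gamma^\pm\ge\Gamma^0/2$, and $\mp(d\Gamma^\pm+d\langle Y\rangle)$ lies between $\Gamma^0\nu$ and $3\Gamma^0\nu$. By It\^o's formula, the continuous finite variation part of $dW^\pm/W^\pm$ is
\[
\xi\cdot b\,ds+\tfrac12\operatorname{tr}\bigl[(\xi\xi^{\sf T}-(\Gamma^\pm)^{-1})(d\Gamma^{\pm,c}+d\langle Y\rangle)\bigr].
\]
Multiplied by $\pm1$, this is at most $(\Gamma^0(\xi)^{1/2}-\frac12\Gamma^0(\xi)+3n)\,\nu^c\le C_n\nu^c$.

For the jumps, note that $\Gamma'\le\Gamma''\le(1+a)\Gamma'$ implies $g_{\Gamma'}\le(1+a)^{n/2}g_{\Gamma''}$. Hence $\pm\log(W_s^\pm/W_{s-}^\pm)\le C_n\nu\{s\}$. It follows that $e^{-C_n\nu(s_0,s]}W_s^+$ is a bounded supermartingale, and $e^{C_n\nu(s_0,s]}W_s^-$ a bounded submartingale. Compare times $s_0$ and $s_1$, integrate against a non-negative test function of $y$, and let $\delta\to0$. The same comparison of Gaussian densities replaces $\Gamma^\pm_{s_0}$ by $(1\pm2\eta)\Gamma$.
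\end{proof}

\begin{prop}\label{sand}
Let $w=u_\Lambda$, and let $z_1,\dots,z_m\in D^*$ be distinct, with $0\le s_0<t_i\le s_0+h$. For $\zeta\in(\R^d)^m$, put $\phi_\zeta=\sum\zeta_iS_{z_i}$ and
\[
\Gamma(\zeta)=\int_{s_0}^\infty\|\Sigma(s_0,\cdot)^{\sf T}\phi_\zeta(r,\cdot)\|_\cH^2\,dr.
\]
If $\Lambda h^{\gamma/2}\le c_m$, the conditional density of $(w(z_i)-w^{s_0}(z_i))_{i\le m}$ given $\cF_{s_0}$ satisfies both bounds of Lemma \ref{ito} with $\eta=C_m\Lambda h^{\gamma/2}$.
\end{prop}

\begin{proof}
Take $Y_s=(w^s(z_i))_i$ and $s_1=\max t_i$. Between consecutive elements $t'<t''$ of $\{s_0,t_1,\dots,t_m\}$, introduce the updating times $t''-2^{-j}(t''-t')$, $j\ge0$. Let $[s]$ be the last updating time not exceeding $s$, and let $t_*$ be the first $t_i$ exceeding $s$. Then $s-[s]\le t_*-s$. Define
\[
\Gamma_s(\zeta)=\int_s^\infty\|\Sigma([s],\cdot)^{\sf T}\phi_\zeta(r)\|_\cH^2\,dr,\qquad\Gamma_s^0(\zeta)=c\int_s^\infty\|\phi_\zeta(r)\|_\cH^2\,dr.
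\]
Apply Lemma \ref{lnd} to the points with $t_i>s$. For small $c$, it gives $\Gamma_s\ge\Gamma_s^0$. It also gives $\phi_\zeta=\sum c_e\phi_e$ from time $s$ on, with $\sum\|c_e\|^2\le C\Gamma^0_s(\zeta)$.

Put $\bar\phi(r,x)=(1+\|x\|)\|\phi_\zeta(r,x)\|$, and apply Lemma \ref{kern} to each $\phi_e$. If an endpoint of $e$ has time less than $s+\ell_e^2$, estimate its two kernels at time $s$ separately. We obtain
\[
\|\bar\phi(s)\|_\cH^2\le\frac{C\Gamma_s^0(\zeta)}{t_*-s},\qquad
\|\bar\phi(s)\|_{L^1}^2\le\frac{C\Gamma_s^0(\zeta)}{(t_*-s)^H},\qquad
\int_s^\infty\|\bar\phi(r)\|_\cH^2\,dr\le C\Gamma^0_s(\zeta).
\]
By \eqref{hold} and the first bound, between updating times,
\[
|d\Gamma_s(\zeta)+d\langle\zeta\cdot Y\rangle_s|\le C\Lambda(t_*-s)^{\gamma/2-1}\Gamma_s^0(\zeta)\,ds.
\]
The second bound gives $|\zeta\cdot b_s|\le C\Lambda(t_*-s)^{-H/2}\Gamma_s^0(\zeta)^{1/2}$. By the third, the jump at an updating time $s''$ with predecessor $s'$ is at most $C\Lambda(s''-s')^{\gamma/2}\Gamma^0_{s''}(\zeta)$. There are no jumps at the $t_i$. Thus \eqref{hyp} holds with a deterministic measure of mass at most $C_m\Lambda h^{\gamma/2}$.
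\end{proof}

\subsection{A local limit theorem}

In this subsection, $h=\Lambda^{-4/\gamma}$, so that $\Lambda h^{\gamma/2}=1/\Lambda$. Define $c_0$ by $\int_{t-h}^t\|S_z(r)\|_\cH^2\,dr=c_0h^H$. We use the following elementary fact. If the mean of a Gaussian law stays bounded and its covariance stays comparable to the identity, then changing them by $O(\eta)$ changes the density at $Z$ by at most $C\eta e^{-c\|Z\|^2}$.

\begin{prop}\label{one}
For $z\in D^*$, $u(z)$ has a continuous density $p_z$, and $u_\Lambda(z)$ has a density $p_z^\Lambda$. With $w=u_\Lambda$, $s=t-h$ and $\Theta=\Sigma(s,x)$, put $\bar p=\E\,g_{c_0h^H\Theta\Theta^{\sf T}}(\cdot-w^s(z))$. Uniformly in $z$ and in large $\Lambda$ and $C'$,
\[
\|p_z\|_\infty+\|\E\,g_{C'h^HI}(\cdot-w^s(z))\|_\infty\le C,\qquad\|p_z-p_z^\Lambda\|_\infty+\|p_z-\bar p\|_\infty\le C/\Lambda.
\]
\end{prop}

\begin{proof}
Use Proposition \ref{sand} with $m=1$. By \eqref{hold} and Lemma \ref{kern}, $\Gamma=c_0h^H(\Theta\Theta^{\sf T}+O(1/\Lambda))$. The upper bound gives $\|p^\Lambda_z\|_\infty\le Ch^{-dH/2}$. The lower bound, convolved with a Gaussian density, gives $\E\,g_{C'h^HI}(\cdot-w^s(z))\le C\|p_z^\Lambda\|_\infty$. The two bounds together then give
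\[
\|p_z^\Lambda-\bar p\|_\infty\le C\Lambda^{-1}\|p^\Lambda_z\|_\infty.
\]
This also applies to $u_{\Lambda'}$, $\Lambda\le\Lambda'\le2\Lambda$, with the same $h$. The two functions $\bar p$ differ by at most $Ch^{-dH/2}\P\{T_\Lambda<T\}\le C/\Lambda$. Hence
\[
\|p_z^{\Lambda'}-p_z^\Lambda\|_\infty\le C\Lambda^{-1}\bigl(1+\|p_z^\Lambda\|_\infty+\|p_z^{\Lambda'}\|_\infty\bigr).
\]
Iterating dyadically shows that the $p_z^\Lambda$ are uniformly bounded and converge at rate $1/\Lambda$. By \eqref{Nmom}, the limit is the density of $u(z)$. It is a uniform limit of the continuous functions $\bar p$.
\end{proof}

Put $\omega(z,y)=(|z|^H+\|y\|)^{-d}$. Summing over dyadic annuli gives
\begin{equation}\label{om}
\int\omega(z,y)\,dz\le C\Ka(\|y\|),\qquad\int_{|z|\ge\ell}\omega(z,y)\,dz\le C_\ell.
\end{equation}
When $\alpha=0$, $z$ is restricted here to a bounded set, and $\|y\|\le\operatorname{diam}\mathbb B$.

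Given distinct points $z_0,\dots,z_m$, choose a minimal spanning tree for the distance $|\cdot|$. For an edge $e=(i,j)$, write $z_e=z_i-z_j$ and $y_e=y_i-y_j$, and put
\[
\cT=\prod_e\omega(z_e,y_e).
\]
Let $p^X_\Theta$ be the density of $(y_0+\Theta X(z_i-z_0))_{1\le i\le m}$ at $(y_1,\dots,y_m)$. By Lemma \ref{Xlem}(b), for $\Theta,\Theta'$ in the range of $\sigma$,
\begin{equation}\label{Xtree}
p_\Theta^X\le C_m\cT,\qquad|p^X_\Theta-p^X_{\Theta'}|\le C_m\|\Theta-\Theta'\|\,\cT.
\end{equation}

\begin{prop}\label{llt}
Fix $m\ge1$. For each large $\Lambda$, there is $\ell>0$ such that the density $p^\Lambda_{z_0,\dots,z_m}$ of $(u_\Lambda(z_i))_i$ satisfies
\begin{equation}\label{llteq}
\bigl|p^\Lambda_{z_0,\dots,z_m}(y_0,\dots,y_m)-p_{z_0}(y_0)\,p^X_{\sigma(y_0)}\bigr|\le C_m\Lambda^{-1}\cT
\end{equation}
whenever the distinct points $z_i\in D$ are at mutual distances at most $\ell$. Moreover,
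\begin{equation}\label{two}
p^\Lambda_{z,z'}(y,y')\le C_\Lambda\,\omega(z-z',y-y')\qquad(z\ne z'\in D,\ y,y'\in\mathbb B).
\end{equation}
\end{prop}

\begin{proof}
Let $w=u_\Lambda$, $s=t_0-h$ and $\Theta=\Sigma(s,x_0)$. Apply Proposition \ref{sand} from time $s$, in the coordinates
\[
Z_0=h^{-H/2}(y_0-w^s(z_0)),\qquad Z_e=|z_e|^{-H}y_e.
\]
We compute $\Gamma$ with Lemma \ref{kern}. Replacing $\Sigma(s,\cdot)$ by $\Theta$ changes its entries by $O(\Lambda h^{\gamma/2})$. The covariance of $Z_0$ and $Z_e$ is $O((\ell/\sqrt h)^\vartheta)$. Extending the time integral to $-\infty$ changes the covariance of $Z_e$ and $Z_{e'}$ by $O((\ell^2/h)^{1-H})$. So for small $\ell$, $\Gamma$ is within $O(1/\Lambda)$ of a block diagonal matrix. Its blocks are $c_0\Theta\Theta^{\sf T}$ and the covariance of the normalized edge increments of $\Theta X$.

The conditional mean $\bar Z$ of $(Z_e)_e$ has $L^p$ norm at most $C_{\Lambda,p}\ell^{1-H}$. On the event $\Omega_1=\{T_\Lambda=T,\ \|\bar Z\|\le1/\Lambda\}$, we also have
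\[
\|\Theta-\sigma(y_0)\|\le C\bigl(\|u(s,x_0)-w^s(z_0)\|+h^{H/2}\|Z_0\|\bigr)\le C\Lambda^{-1}(1+\|Z_0\|).
\]
On $\Omega_1$, the conditional density is therefore
\[
g_{c_0h^H\Theta\Theta^{\sf T}}(y_0-w^s(z_0))\,p^X_{\sigma(y_0)}+O(\Lambda^{-1})\,g_{C'h^HI}(y_0-w^s(z_0))\,\cT.
\]
Off $\Omega_1$, both the conditional density and the first term here are at most $Ch^{-dH/2}(1+\|\bar Z\|)^{dm}\cT$. By \eqref{Nmom}, their expectation over $\Omega_1^c$ is at most $C\cT/\Lambda$ when $\ell$ is small. Proposition \ref{one} now gives \eqref{llteq}.

This implies \eqref{two} for $|z-z'|\le\ell$. For the other pairs, it suffices to bound the density by $C_\Lambda$. If $|t-t'|\le h$, use Proposition \ref{sand} from time $t\wedge t'-h$, with Lemma \ref{lnd}. Otherwise, use the one-point conditional bound twice.
\end{proof}

\section{Proof of Theorem \ref{tech}(a) and (b)}\label{s4}

\subsection{A measure adapted to the target}

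Put $r_n=2^{-n}$. A cube of level $n$ is a half-open dyadic cube $q\subset\R^d$ of side $r_q=r_n$. Fix a level $n_0\ge1$ and a non-empty compact set $A\subset O$. Choose a finite union $A'$ of cubes of a common level at least $n_0$, with $A\subset A'\subset O$. We consider only cubes of level at least $n_0$ that meet $A'$. For a measure $\mu$, put
\[
a(q)=\mu(q)\,r_q^{-\alpha},\qquad V(q)=1-\sum_{q'\supsetneq q}a(q'),\qquad\theta(q)=a(q)/V(q).
\]

\begin{lem}\label{tree}
There is a measure $\mu$ on $A'$, with bounded density $f_1$, such that $\sum_{q\ni y}a(q)=1$ for all $y\in A'$. For $y\in A'$ and $0<\delta<1$, it satisfies
\begin{equation}\label{wiener}
\sum_{q'\subset q}a(q')\mu(q')=V(q)\mu(q),\qquad\sum_{q\ni y,\ V(q)\ge\delta}\theta(q)\ge c_2\log(1/\delta).
\end{equation}
Moreover, $|\mu|\le C4^{dn_0}\e$. If $\e\le8^{-dn_0}$, then $I_\alpha(\mu)\le C|\mu|$ and $|\mu|\le C\e$. The constants do not depend on $n_0$.
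\end{lem}

\begin{proof}
We construct measures $\mu_q$ for which the sum defining the potential, restricted to subcubes of $q$, equals $1$ on $A'\cap q$. On a constituent cube of $A'$, a multiple of Lebesgue measure will do, since $\alpha<d$. For a larger cube, let $\mu'$ be the sum of the measures of its children, and set $\mu_q=\mu'/(1+r_q^{-\alpha}|\mu'|)$. Let $\mu$ be the sum of the $\mu_q$ of level $n_0$.

We have $V(q)=\sum_{y\in q'\subset q}a(q')$ for $y\in q\cap A'$. Integrating gives the identity in \eqref{wiener}. Every child $q'$ of $q$ has $V(q')=(1-\theta(q))V(q)$, and some child has $a(q')\ge2^{-d}a(q)$. Thus $1-\theta\ge2^{-d}\theta$, whence $1-\theta\ge e^{-\theta/c_2}$. The product of the factors $1-\theta(q)$ over the cubes in the second sum is less than $\delta$. This proves the inequality.

A dyadic decomposition of $\Ka$, with $2\mu(q)\mu(q')\le\mu(q)^2+\mu(q')^2$ for nearby cubes, gives
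\[
|\mu|^2/\e\le I_\alpha(\mu)\le C\sum_qa(q)\mu(q)+C2^{dn_0}|\mu|^2=C|\mu|+C2^{dn_0}|\mu|^2.
\]
Since $a\le1$ at level $n_0$, we have $|\mu|\le C2^{dn_0}$. This gives $|\mu|\le C4^{dn_0}\e$. Substituting that bound back gives the remaining claims.
\end{proof}

\subsection{Oscillations at several scales}

Let $w=u_\Lambda$. Put $\ell_n=2^{-\lceil n/H\rceil}$, so that $\ell_n^H\asymp r_n$ and $\ell_{n+1}\le\ell_n/2$. Put $\Lambda_n=c_1\ell_n^{-\gamma}$, and let $n_\Lambda$ be the least $n$ with $\Lambda_n\ge\Lambda$. We take $c_1$ so small that Proposition \ref{sand} applies with $m\le2$ and $h=2\ell_n^2$ for $n\ge n_\Lambda$.

A box of level $n$ is a set $R=[i\ell_n^2,(i+1)\ell_n^2)\times\ell_n(j+[0,1)^k)$, with $i\in\mathbb Z$ and $j\in\mathbb Z^k$. Let $\hat R$ be the concentric rectangle with sides seven times as long, and put
\[
R^+=R+(2\ell_n^2,0),\qquad s_R=(i+\tfrac32)\ell_n^2,\qquad\Osc(R)=r_n^{-1}\operatorname{diam}w^{s_R}(\hat R).
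\]
If $R'\subsetneq R$ is a box, then $R'^+$ ends by time $s_R$. We take $\Lambda$ so large that $\hat R\subset D^*$ for every box of level at least $n_\Lambda$ that meets $D$.

\begin{lem}\label{tilt}
Let $z\in D$, $n_1\ge n_\Lambda$ and $\Omega_0\in\cF_{t-\ell_{n_1}^2}$. Let $\cN$ be a finite set of levels at least $n_\Lambda$. For $j\in\cN$, let $R_j$ be a box of level $j$ that meets $D$. For all Borel $\Phi\ge0$,
\[
\E\Bigl[\1_{\Omega_0}\Phi(w(z))\exp\Bigl(2\sum_{j\in\cN}\Osc(R_j)\Bigr)\Bigr]\le Ce^{C|\cN|}\,2^{dn_1}\,\P(\Omega_0)^{1/2}\,\|\Phi\|_1.
\]
\end{lem}

\begin{proof}
Dyadic chaining gives $2\Osc(R_j)\le\sum_{l\ge0}2^{-lH}\max_{Z\in\mathcal Z_{j,l}}Z$. Here $\mathcal Z_{j,l}$ consists of at most $C2^{l(k+2)}$ variables of the form
\[
\pm C(2^{-l}\ell_j)^{-H}\bigl(w_i^{s_{R_j}}(z')-w_i^{s_{R_j}}(z'')\bigr),\qquad|z'-z''|\le C2^{-l}\ell_j.
\]
Choose $c$ so that the weights $\pi_l=c2^{-lH/2}$ sum to $1$. By convexity, and because $\sum_l\pi_l\log|\mathcal Z_{j,l}|\le C$,
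\[
e^{2\Osc(R_j)}\le C\sum_l\frac{\pi_l}{|\mathcal Z_{j,l}|}\sum_{Z\in\mathcal Z_{j,l}}\exp(c^{-1}2^{-lH/2}Z).
\]
It therefore suffices to prove the bound with the exponent replaced by $\sum_jc^{-1}2^{-l_jH/2}Z_j$, for arbitrary $l_j$ and $Z_j\in\mathcal Z_{j,l_j}$.

By Lemma \ref{kern}, the drift part of $Z_j$ is at most $C\Lambda\ell_j^{1-H}\le C$. The martingale part $\mathcal M$ of the exponent satisfies $d\langle\mathcal M\rangle_r\le\varrho(r)^2dr$, where $\varrho=C\sum_j2^{-l_jH/2}[\phi_j]$ is deterministic and $\phi_j$ is a normalized increment kernel at scale $2^{-l_j}\ell_j$. Since $\vartheta\le H/2$, \eqref{orth} gives
\[
\int\varrho^2\le C\sum_{j,j'\in\cN}2^{-\vartheta|j-j'|}\le C|\cN|,\qquad\int_0^t\varrho(r)(t-r)^{-1/2}\,dr\le C|\cN|.
\]
Let $\P'$ have density $\exp(\mathcal M_T-\frac12\langle\mathcal M\rangle_T)$. The expectation to be bounded is at most $e^{C|\cN|}\E'[\1_{\Omega_0}\Phi(w(z))]$.

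Under $\P'$, the process $Y_r=w^r(z)$ keeps its bracket and gains a drift of size at most $C\varrho(r)(t-r)^{(H-1)/2}$. In the proof of Proposition \ref{sand} with $m=1$, we have $\Gamma_r^0=c(t-r)^HI$. So \eqref{hyp} still holds after adding $C\varrho(r)(t-r)^{-1/2}dr$ to $\nu$. By Lemma \ref{ito}, the $\P'$-conditional density of $w(z)$ given $\cF_{t-\ell_{n_1}^2}$ is at most $Ce^{C|\cN|}2^{dn_1}$. Finally, $\P'(\Omega_0)\le e^{C|\cN|}\P(\Omega_0)^{1/2}$ by the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Returns after the first hit}

\begin{prop}\label{detect}
Let $n_0\ge n_1\ge n_\Lambda$, $s\ge0$ and $\Omega_0\in\cF_s$. Let $D_0\subset D\cap\{t\ge s+\ell_{n_1}^2\}$ be compact. Let $D_0^+$ be the union of the $R^+$ over boxes of level at least $n_0$ that meet $D_0$. With $A$, $\mu$, $f_1$ as in Lemma \ref{tree}, put
\[
\mathcal E=\Omega_0\cap\{w(D_0)\cap A\ne\varnothing\},\qquad L=\int_{D_0^+}f_1(w(z))\,dz.
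\]
Then, for $0<\delta\le1/2$,
\begin{equation}\label{det}
\P(\mathcal E\cap\{L<\delta\})\le3\delta^c\,\P(\mathcal E)+C\delta\,2^{dn_1}\P(\Omega_0)^{1/2}|\mu|.
\end{equation}
Consequently,
\begin{equation}\label{upper}
\P\bigl(\Omega_0\cap\{w(D_0)\cap O\ne\varnothing\}\bigr)\le C8^{dn_1}\P(\Omega_0)^{1/2}\e.
\end{equation}
\end{prop}

\begin{proof}
On $\mathcal E$, let $z^*$ be the lexicographically first point of $D_0$, with time ordered first, at which $w\in A$. Its time coordinate is a stopping time. Let $R_n\ni z^*$ and $q_n\ni w(z^*)$ be the box and the cube of level $n$. Consider only the levels $n\ge n_0$ with $V(q_n)\ge\delta$; their number has a deterministic bound. Call such a level \emph{good} if $\Osc(R_n)\le K$, where $K$ is a constant chosen below. Put $W=c_2\log(1/\delta)$.

\medskip\noindent\emph{Step 1: there are enough good levels.}
Say that a cube with $V(q)\ge\delta$ has class $i\ge0$ if $2^{-i-1}<\theta(q)\le2^{-i}$. Since $\sum_qa(q)^2r_q^\alpha=|\mu|$,
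\begin{equation}\label{class}
\sum_{q\text{ of class }i}r_q^\alpha\le4^{i+1}\delta^{-2}|\mu|.
\end{equation}
Call class $i$ \emph{long} if at least $2^{i/2}W/7$ of the $q_n$ belong to it. The other classes contribute at most $W/2$ to $\sum_n\theta(q_n)$. If at least half the levels in each long class are good, then \eqref{wiener} gives
\begin{equation}\label{goodsum}
\sum_{n\text{ good}}\theta(q_n)\ge W/8.
\end{equation}

Suppose instead that more than half the levels of some long class $i$ are not good. Let $n$ be its last level, and put $q=q_n$, $R=R_n$. The set $\cN$ of levels of this class is determined by $q$, and the boxes $R_j$, $j\in\cN$, are the ancestors of $R$ at these levels. Fix deterministic points $y_q\in q$ and $z_R\in R\cap D_0$. Then
\[
\|w(z_R)-y_q\|\le r_n(\sqrt d+\Osc(R)),\qquad\sum_{j\in\cN}\Osc(R_j)\ge K|\cN|/2.
\]
Apply Lemma \ref{tilt} with $\Phi=e^{-\|\cdot-y_q\|/r_n}$. For a given pair $(q,R)$, the probability that this happens on $\Omega_0$ is at most
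\[
C2^{dn_1}\P(\Omega_0)^{1/2}\,r_q^d\,e^{(C-K/2)|\cN|}.
\]
There are at most $Cr_q^{-Q}$ boxes $R$ for each $q$. Choose $K$ with $(K/2-C)c_2/7\ge3$. By \eqref{class}, the probability that $\mathcal E$ occurs and \eqref{goodsum} fails is at most
\[
C2^{dn_1}\P(\Omega_0)^{1/2}|\mu|\sum_{i\ge0}4^{i}\,\delta^{3\cdot2^{i/2}-2}\le C\delta\,2^{dn_1}\P(\Omega_0)^{1/2}|\mu|.
\]

\noindent\emph{Step 2: each good level gives a chance to return.}
Put $L_n=\int_{R_n^+}(f_1\1_{q_n})(w(z))\,dz$ and $s_n=s_{R_n}$. The $s_n$ are discrete stopping times, and goodness of $n$ is known at time $s_n$. Condition on $\cF_{s_n}$, with $n$ good, and write $q=q_n$.

For $z\in R_n^+$, the point $w^{s_n}(z)$ is within $Kr_n$ of $q$. By Proposition \ref{sand}, the density of $w(z)$ is at least $cr_n^{-d}$ on $q$. Hence
\[
\E[L_n\mid\cF_{s_n}]\ge c\,a(q).
\]
Interior estimates for the heat equation give $\|w^{s_n}(z)-w^{s_n}(z')\|\le C|z-z'|^H$ on $R_n^+$. By Proposition \ref{sand} and Lemma \ref{lnd}, the density of $(w(z),w(z'))$ on $q\times q$ is then at most $Cr_n^{-d}\omega(z-z',y-y')$. Integrating and using \eqref{wiener}, we get
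\begin{align*}
\E[L_n^2\mid\cF_{s_n}]&\le Cr_n^{-\alpha}\sum_{j\ge n}r_j^{-\alpha}\,\mu^{\otimes2}\{(y,y')\in q^2:\|y-y'\|\le\sqrt d\,r_j\}\\
&\le Cr_n^{-\alpha}\sum_{q'\subset q}a(q')\mu(q')=C\,a(q)V(q).
\end{align*}
Thus $L_n/V(q)$ has mean at least $c\theta(q)$ and second moment at most $C\theta(q)$. Use $e^{-x}\le1-\tau x+\tau^2x^2/2$ with a small fixed $\tau$, and recall that $V(q)\ge\delta$. This gives
\[
\E[e^{-L_n/\delta}\mid\cF_{s_n}]\le\exp\bigl(-c\,\theta(q_n)\1_{\{n\text{ good}\}}\bigr).
\]
The variables attached to levels larger than $n$ are $\cF_{s_n}$-measurable, and $L\ge\sum L_n$. Successive conditioning yields
\[
\E\Bigl[\1_{\mathcal E}\exp\Bigl(-L/\delta+c\sum_{n\text{ good}}\theta(q_n)\Bigr)\Bigr]\le\P(\mathcal E).
\]
Together with Step 1, this proves \eqref{det}.

\medskip
For \eqref{upper}, take $n_0=n_1$ and fix $\delta$ with $3\delta^c\le1/2$. By Proposition \ref{sand}, $\E[\1_{\Omega_0}L]\le C2^{dn_1}\P(\Omega_0)|\mu|$. Markov's inequality and \eqref{det} give $\P(\mathcal E)\le C2^{dn_1}\P(\Omega_0)^{1/2}|\mu|$. Use Lemma \ref{tree} and let $A\uparrow O$.
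\end{proof}

\subsection{Removing the stopping time}

The bound \eqref{Nmom} does not suffice here, since errors must be small compared with $\e$.

\begin{lem}\label{stop}
Outside an event of probability at most $C\e/\Lambda$, neither $u$ nor $u_\Lambda$ takes a value in $O$ on $D\cap\{t>T_\Lambda\}$. In that case, $f(u)=f(u_\Lambda)$ on $D$ for every $f$ that vanishes off $O$.
\end{lem}

\begin{proof}
Let $w$ be $u$ or $u_\Lambda$, and suppose that $w(z)\in O$ with $z\in D$ and $t>T_\Lambda$. Then $N:=N_w(t)\ge\Lambda$. Choose two points, at some distance $\ell\le1$, for which the quotient defining $N_w(t)$ is at least $N/2$. Move both back in time by $(c\ell)^2$, where $3c^\gamma=1/4$. The quotient remains at least $N/4$, so
\[
N_w'(t-c^2\ell^2)\ge N\ell^{-\gamma/2}/4.
\]
Let $n$ be the least level with $2\ell_n^2\le c^2\ell^2$ and $\Lambda_n\ge N$. Then $n\ge n_\Lambda$, and minimality gives $N\ell^{-\gamma/2}/4\ge c'\ell_n^{-\gamma/2}$. Let $R\ni z$ be the box of level $n$, and let $s$ be its initial time minus $\ell_n^2$. Then the event
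\[
\Omega_0=\{N_w'(s)\ge c'\ell_n^{-\gamma/2}\}\in\cF_s
\]
occurs. For fixed $R$, \eqref{Nmom} gives $\P(\Omega_0)\le C_p\ell_n^p$ for every $p$.

If $w=u$, then $w(z)=u_{\Lambda_n}(z)$, because $N\le\Lambda_n$. So in both cases \eqref{upper} applies, to $u_{\Lambda_n}$ or to $u_\Lambda$, with $n_1=n$ and $D_0=\bar R\cap D$. Summing over $R$ and $n$, with $p$ large, bounds the probability by
\[
C_p\,\e\sum_{n\ge n_\Lambda}\ell_n^{-k-2}\,8^{dn}\,\ell_n^{p/2}\le C\e/\Lambda.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(a)]
Take $s=0$, $\Omega_0=\Omega$, $D_0=D$ and $n_1=n_\Lambda$. For a fixed $\Lambda$, \eqref{upper} and Lemma \ref{stop} give $\Pi(O)\le C\e$.

Given $\eta$, fix a large $\Lambda\ge1/\eta$. Choose a compact $A\subset O$ with $\Pi(O)-\Pi(A)\le\eta\e$. Suppose that $\e\le8^{-dn_0}$, with $n_0$ to be chosen. The right side of \eqref{det} is at most $C_\Lambda(\delta^c+\delta)\e$. Fix $\delta$, independently of $n_0$, so that this is at most $\eta\e$.

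Let $f_2=f_1\1_{\{U\mu\le K'\}}$. By Lemma \ref{tree} and Markov's inequality, $\|f_1-f_2\|_1\le C\e/K'$. By Proposition \ref{one},
\[
\E\Bigl(L-\int_Df_2(u_\Lambda(z))\,dz\Bigr)^+\le C\e\bigl(1/K'+\operatorname{Leb}(D^+\setminus D)\bigr).
\]
Choose $K'$ and $n_0$ so that this is at most $\eta\delta\e$, and put $f=2f_2/\delta$. By \eqref{maxp}, $f\in\cK_\lambda(O)$ with $\lambda$ depending only on $\eta$. By Markov's inequality and Lemma \ref{stop}, $\P\{u(D)\cap O\ne\varnothing,\ L_f<1\}\le C\eta\e$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(b)]
Clearly $\Pi(O)\le\sum\Pi(O_i)$. By Lemma \ref{qadd}, $\sum\Cp(O_i)\le2\e$. Take $f_i\in\cK_\lambda(O_i)$ from (a), and put $L_i=\int_Df_i(u_\Lambda(z))\,dz$. Bonferroni's inequality, Lemma \ref{stop}, \eqref{two} and \eqref{om} give
\begin{align*}
\Pi(O)&\ge\sum_i\P\{L_i\ge1\}-\sum_{i\ne j}\E[L_iL_j]-C\e/\Lambda\\
&\ge\sum_i\Pi(O_i)-C(\eta+1/\Lambda)\e-C_\Lambda\lambda^2\rho^{-\alpha}\e^2.
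\end{align*}
Let $\e\rho^{-\alpha}\to0$, and then $\eta\to0$ and $\Lambda\to\infty$.
\end{proof}

\section{Proof of Theorem \ref{tech}(c) and (d)}\label{s5}

In this section, $f_0,f\in\cK_\lambda(O)$, and constants may depend on $\lambda$.

\subsection{Comparison of moments}

We shall often integrate $\cT f_0(y_0)\prod_{i\ge1}f(y_i)$ over $z_1,\dots,z_m$ and all the $y_i$. Sum over the possible trees, and take the $z_e$ as variables. By \eqref{om}, each edge produces a factor $C\Ka(\|y_e\|)$. Then integrate the $y_i$ from the leaves towards any chosen root. The result is at most $C_m\e$. If some edge is required to have length at least $\ell$, the tree splits in two and the result is at most $C_{m,\ell}\e^2$. We call these the \emph{tree bounds}.

Let $\mathbb V=\R^{1+k}$ if $d>Q$, and $\mathbb V=\{t>0,\ |z|\le1\}$ if $d=Q$. Put
\[
\tilde L(y)=\int_{\mathbb V}f(y+\sigma(y)X(z))\,dz,\qquad L(z_0)=\int_Df(u_\Lambda(z))\,dz,
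\]
where the second integral is restricted to $t>t_0$ if $d=Q$.

\begin{lem}\label{mom}
For $m\ge0$ and $\Lambda$ large depending on $m$,
\[
\Bigl|\E\int_Df_0(u_\Lambda(z_0))L(z_0)^m\,dz_0-\int f_0(y)G(y)\,\E[\tilde L(y)^m]\,dy\Bigr|\le C_m\frac\e\Lambda+C_{m,\Lambda}\,\e^{3/2}.
\]
\end{lem}

\begin{proof}
For $m=0$, use Proposition \ref{one}. Otherwise, expand both sides as integrals over $z_0,\dots,z_m$. Choose $\ell\le1/\Lambda$ so that Proposition \ref{llt} applies to at most $2m$ points.

Consider first the configurations of diameter at most $\ell$. Those with $z_0$ within $\ell$ of $\partial D$ contribute $O(\ell\e)$ to each side. For the others, \eqref{llteq} and the tree bounds show that the two sides differ by $O(\e/\Lambda)$.

Configurations of larger diameter contribute at most $C_{m,\ell}\e^2$ on the Gaussian side. On the other side, put $\bar f=f_0+f$ and
\[
\bar L=\int_D\bar f(u_\Lambda(z))\,dz,\qquad Y=\iint_{|z-z'|>\ell}\bar f(u_\Lambda(z))\,\bar f(u_\Lambda(z'))\,dz\,dz'\le\bar L^2.
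\]
By \eqref{two}, $\E Y\le C_{m,\Lambda}\e^2$. Split $D$ into finitely many sets of diameter at most $\ell$. Convexity, \eqref{llteq} and the tree bounds then give $\E\bar L^{2m}\le C_{m,\Lambda}\e$. The contribution is at most
\[
C_m\E[Y\bar L^{m-1}]\le C_m(\E Y)^{1/2}(\E\bar L^{2m})^{1/2}\le C_{m,\Lambda}\,\e^{3/2}.\qedhere
\]
\end{proof}

From now on, let $\Lambda=\Lambda(\e)$ tend to infinity so slowly that the error in Lemma \ref{mom} is $o(\e)$ for every $m$. By Lemma \ref{stop}, it suffices to prove (c) and (d) with $u_\Lambda$ in place of $u$.

We use the method of moments in the following form. Consider two sequences of finite measures on $[0,\infty)$. Suppose that for each $m$ their $m$-th moments differ by $o(1)$, and that those of one sequence are at most $C(Cm)^{2m}$. Then their integrals of any bounded continuous function differ by $o(1)$. Indeed, subsequential weak limits have equal moments, so they coincide by Carleman's criterion on the half-line. We apply this to our measures divided by $\e$, along arbitrary sequences of admissible data. This gives the asserted uniformity.

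\subsection{The case $d>Q$}

\begin{lem}\label{carl}
If $d>Q$, $f\ge0$ and $Uf\le\lambda$, then $\E\bigl(\int f(X(z))\,dz\bigr)^m\le(Cm)^{2m}$.
\end{lem}

\begin{proof}
Put $z_0=0$ and $y_0=0$. Given $X(z_i)=y_i$ for $i\le j$, let $\bar y(z)$ and $\varsigma(z)^2I$ be the conditional mean and covariance of $X(z)$. Let $\xi_j^2$ be the quadratic form of the inverse covariance matrix of $(X(z_i))_{1\le i\le j}$, evaluated at $(y_i)$. We claim that
\begin{equation}\label{step}
\iint f(y)\,\varsigma(z)^{-d}\exp\Bigl(-\frac{\|y-\bar y(z)\|^2}{4\varsigma(z)^2}\Bigr)dy\,dz\le C(j+1)(1+\xi_j^2).
\end{equation}
Consider the points $z$ whose nearest point among $z_0,\dots,z_j$ is $z_i$, and split them into annuli $2^{-n-1}<|z-z_i|\le2^{-n}$, $n\in\mathbb Z$. By Lemma \ref{Xlem}, $\varsigma\asymp2^{-nH}$ there, and $\|\bar y(z)-y_i\|\le2^{-nH}$ on all but $C\xi_j^2$ annuli. Where the latter holds, the Gaussian factor is at most $C\omega(z-z_i,y-y_i)$. These annuli contribute at most $CUf(y_i)\le C$ in total. Each other annulus contributes at most $C$, since $f$ has mass at most $\lambda r^\alpha$ in every ball of radius $r$. This proves \eqref{step}.

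Now write the $m$-th moment using successive conditional densities. Their exponential factors multiply to $e^{-\xi_m^2/2}$. Since $(1+\xi_m^2)^m\le(Cm)^me^{\xi_m^2/4}$,
\[
e^{-\xi_m^2/2}\le(Cm)^m\prod_{j=0}^{m-1}\frac{e^{-(\xi_{j+1}^2-\xi_j^2)/4}}{1+\xi_j^2}.
\]
Integrating from the last point to the first with \eqref{step} gives the bound $(Cm)^mC^mm!$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(c)]
Take $f_0=f$, and note that $\e\to0$ as $\delta\to0$. In the Gaussian term of Lemma \ref{mom}, replace $G$ and $\sigma$ by their values at the center of the ball. By \eqref{Xtree}, the tree bounds and uniform continuity, this costs $o(\e)$. Lemma \ref{carl} allows us to apply the method of moments to $\varphi$. Since $x\varphi(x)=1-e^{-x}$, a linear change of variables gives the claim.
\end{proof}

\subsection{The case $d=Q$}

\begin{lem}\label{kac}
Under the assumptions of Theorem \ref{tech}(d), for each $m$,
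\[
\int f_0(y)G(y)\,\E[\tilde L(y)^m]\,dy=m!\int f_0(y)G(y)\,\kappa_y^m\,dy+o(\e).
\]
\end{lem}

\begin{proof}
Here $dH=k+2$. Scaling, and then the substitution $x=\sqrt t\,x'$, show that for bounded $y$,
\begin{equation}\label{green}
\begin{split}
\int_{t>0,\,|z|\le1/2}g_{v(z)I}(y)\,dz&=\int_{t>0,\ \|y\|^{1/H}\le|z|\le1/2}(2\pi v(z))^{-d/2}\,dz+O(1)\\
&=\kappa\,\mathrm K_0(\|y\|)+O(1).
\end{split}
\end{equation}
Put $z_0=0$ and $y_j=y+\sigma(y)X(z_j)$. Let $\mathbb M_m$ be the measure $f_0(y)\,dy\,d\P\prod_{j=1}^mf(y_j)\,dz_j$, restricted to $z_j\in\mathbb V$ and $t_1<\dots<t_m$. By induction, it suffices to prove that, for each bounded function $\psi$ of $y$,
\begin{equation}\label{rec}
\int\psi\,d\mathbb M_{m+1}=\int\psi\,\kappa_y\,d\mathbb M_m+o(\e).
\end{equation}
Define $\xi_m$ as in the proof of Lemma \ref{carl}. The Gaussian density absorbs the factor $(1+\xi_m)^2$, so the tree bounds, rooted at $m$, give
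\begin{equation}\label{aux}
\int(1+\xi_m)^2\,d\mathbb M_m\le C\e,\qquad\int|Uf(y_m)-1|\,d\mathbb M_m\le C\e^2.
\end{equation}

Write $z=z_{m+1}-z_m$, and fix a small $\eta>0$. Configurations with $|z_m|>1/2$ or $|z|>1/2$ have mass $O(\e^2)$. Those with $t<\eta|z|^2$ have mass $O(\eta\e)$. To see the latter, let $e$ be the longest edge on the path from $z_m$ to $z_{m+1}$ in the tree. Once the other edge vectors are fixed, the time component of $z_e$ lies within $C\eta|z_e|^2$ of a fixed number. This leaves a proportion $O(\eta)$ of each dyadic annulus, so the factor for $e$ in the tree bound is multiplied by $C\eta$.

It remains to integrate over $\{t\ge\eta|z|^2,\ |z|\le1/2\}$, conditionally on $X(z_1),\dots,X(z_m)$. Let $b_n$ be the supremum, over $2^{-n-1}<|z|\le2^{-n}$, of the $L^2$ norm of the projection of $2^{nH}(X_1(z_m+z)-X_1(z_m))$ on the span of the conditioning variables. By Lemma \ref{Xlem}(c), $\sum b_n^2\le Cm$. On this annulus, the conditional mean of $X(z_m+z)-X(z_m)$ has norm at most $\xi_mb_n2^{-nH}$. Its conditional variance is within $b_n^24^{-nH}$ of $v(z)$, and is at least $ct^H$ by Lemma \ref{Xlem}(b).

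If $(1+\xi_m)b_n\le\eta$, the conditional density therefore differs from $g_{v(z)I}$ by at most $C\eta\,\omega(z,\cdot)$. These annuli produce a total error $O(\eta)$. There are at most $C(1+\xi_m)^2/\eta^2$ other annuli. Each contributes at most $C_\eta\|f\|_1$, with either density. Restoring the region $t<\eta|z|^2$ in the integral of $g_{v(z)I}$ costs another $O(\eta)$. By \eqref{green}, the conditional expectation of $\int f(y_{m+1})\,dz$ is thus
\[
\kappa_y\,Uf(y_m)+O(\eta)+O_\eta\bigl(\e(1+\xi_m)^2\bigr).
\]
Integrate using \eqref{aux}, and let $\e\to0$ and then $\eta\to0$. This proves \eqref{rec}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tech}(d)]
The moments in Lemma \ref{kac} are those of a mixture of exponential laws with bounded means $\kappa_y$. By Lemma \ref{mom} and the method of moments,
\[
\E\int_Df_0(u_\Lambda(z_0))\,e^{-\tau L(z_0)}\,dz_0=\int\frac{f_0(y)G(y)}{1+\tau\kappa_y}\,dy+o(\e).
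\]
The second assertion of (d) follows because $L(z_0)\le\int_Df(u_\Lambda)$. For the first, take $f_0=f$ and use the chain rule in the time variable:
\[
\tau\int_Df(u_\Lambda(z_0))\,e^{-\tau L(z_0)}\,dz_0=1-\exp\Bigl(-\tau\int_Df(u_\Lambda(z))\,dz\Bigr).\qedhere
\]
\end{proof}

\appendix
\section{Appendix}

For a function $\phi(r,x)$, write $[\phi](r)=\|\,|\phi(r,\cdot)|\,\|_\cH$. A \emph{normalized increment kernel at scale $\ell$} is a function $\ell^{-H}(S_z-S_{z'})$ with $|z-z'|\le C\ell$.

\begin{lem}\label{kern}
For $r<t$, we have $[S_z](r)=c(t-r)^{(H-1)/2}$ and $\|S_z(r)\|_{L^1}=1$. For $r\le t\wedge t'-|z-z'|^2$, the norms of $S_z-S_{z'}$ are at most $C|z-z'|(t-r)^{-1/2}$ times these quantities.

Up to constants, these upper bounds persist when the kernels are multiplied by $1+\|\cdot-x_0\|/\rho$, provided that $x,x'$ are within $C\rho$ of $x_0$ and $t\vee t'-r\le C\rho^2$.

Finally, there is $\vartheta\in(0,H/2]$ such that normalized increment kernels $\phi,\phi'$ at scales $\ell\le\ell'$ satisfy
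\begin{equation}\label{orth}
\int[\phi][\phi']\,dr\le C(\ell/\ell')^\vartheta,\qquad\sup_{\tau}\int_{-\infty}^\tau[\phi](r)(\tau-r)^{-1/2}\,dr\le C.
\end{equation}
The first bound also holds for $\phi'=\ell'^{-H}S_z\1_{\{r>t-\ell'^2\}}$.
\end{lem}

\begin{proof}
In the stated range of $r$, the mean value theorem gives
\[
|S_z-S_{z'}|(r,\cdot)\le C|z-z'|(t-r)^{-1/2}S(C(t-r),x-\cdot).
\]
The first assertions follow by scaling. They imply that $\|[\phi]\|_{L^p(\R)}\le C\ell^{2/p-1}$ for $p$ in a neighborhood of $2$, and likewise for $\phi'$. H\"older's inequality gives the first bound in \eqref{orth}. For the second, use it with $p>2$ on $\{\tau-r\le\ell^2\}$, and with $p<2$ on the rest.
\end{proof}

Let $\mathcal L=\partial_t-\frac12\Delta$. For $\psi\in C_c^\infty(\R^{1+k})$,
\begin{equation}\label{repro}
\psi(z)=\iint S_z\,\mathcal L\psi,\qquad\Bigl|\iint\phi\,\mathcal L\psi\Bigr|\le C_\psi\Bigl(\int\|\phi(r)\|_\cH^2\,dr\Bigr)^{1/2}.
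\end{equation}
The inequality follows from the Fourier representation of the $\cH$-norm, whose weight is $c\|\xi\|^{\beta-k}$. If $\psi$ comes from a bounded family of test functions by translation and parabolic rescaling to size $\ell$, then $C_\psi\le C\ell^{-H}$. Dominating $|\mathcal L\psi|$ by a bump function also gives $\iint|\phi||\mathcal L\psi|\le C\ell^{-H}(\int[\phi]^2)^{1/2}$.

\begin{lem}\label{lnd}
Let $z_1,\dots,z_m$ be distinct, with $s<t_i\le s+h$. Add a vertex $\partial$ at distance $(t_i-s)^{1/2}$ from $z_i$, and take a minimal spanning tree. For an edge $e=(i,j)$ of length $\ell_e$, put $\phi_e=\ell_e^{-H}(S_{z_i}-S_{z_j})$, where the kernel of $\partial$ is $0$. Write $\phi=\sum\zeta_iS_{z_i}=\sum c_e\phi_e$.

Let $\Theta(x)$ be a matrix function with $\|\Theta\|,\|\Theta^{-1}\|\le C$, such that $\|\Theta(x)-\Theta(x_i)\|\le\eta$ whenever $\|x-x_i\|\le\sqrt h$. If $\eta\le c_m$, then, with constants depending on $m$,
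\[
\int_s^\infty\|\Theta^{\sf T}\phi(r)\|_\cH^2\,dr\asymp\sum_e\|c_e\|^2.
\]
\end{lem}

\begin{proof}
The upper bound follows from Lemma \ref{kern}. For the lower bound, remove an edge $e$, and let $P$ be the component that does not contain $\partial$. By minimality, $P$ is at distance at least $\ell_e$ from every other vertex.

For $i\in P$, let $\chi_i$ be a rescaled bump function, equal to $1$ at $z_i$ and supported within $\ell_e/2$ of it. Put $\psi_i=\chi_i\prod_{j\in P,\,j<i}(1-\chi_j)$. Then $\sum\psi_i$ is supported in $\{t>s\}$, equals $1$ on $P$, and vanishes at the other points. By \eqref{repro},
\[
\pm c_e=\ell_e^H\sum_{i\in P}\iint\phi\,\mathcal L\psi_i.
\]
On the support of $\psi_i$, we have $\phi=(\Theta(x_i)^{\sf T})^{-1}\Theta^{\sf T}\phi+O(\eta\|\phi\|)$. Hence
\[
\|c_e\|^2\le C_m\int_s^\infty\|\Theta^{\sf T}\phi\|_\cH^2\,dr+C_m\eta^2\sum_{e'}\|c_{e'}\|^2.
\]
Sum over $e$ and absorb the last term.
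\end{proof}

\begin{lem}\label{Xlem}
{\rm(a)} With the noise extended to all real times, $X(z)=\iint(S_z-S_0)\,dF$ in law.

{\rm(b)} The conditional variance of $X_1(z)$ given $X(z_1),\dots,X(z_j)$ is comparable to $\min_{0\le i\le j}|z-z_i|^{2H}$, where $z_0=0$, uniformly in $j$. Along a minimal spanning tree of $m+1$ points, the normalized increments of $X$ have covariance comparable to the identity, with constants depending on $m$.

{\rm(c)} If $|z_n-z|\le2^{-n}$ for $n\in\mathbb Z$, then for every $Y\in L^2$,
\[
\sum_n4^{nH}\bigl(\E[Y(X_1(z_n)-X_1(z))]\bigr)^2\le C\,\E[Y^2].
\]
\end{lem}

\begin{proof}
(a) The stochastic integral has stationary increments. Since $\Delta\|x\|^{2-\beta}=(2-\beta)(k-\beta)\|x\|^{-\beta}$, formula \eqref{vario} gives $\partial_tv(t,x)=\E\|x+\sqrt tZ\|^{-\beta}$ for $t>0$. By the semigroup property, for $t\ge0$,
\[
\int_{-R}^t\|S_z-S_0\|_\cH^2\,dr=v(t,x)+\tfrac12v(2t+2R,0)+\tfrac12v(2R,0)-v(t+2R,x).
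\]
The last three terms sum to $O(R^{H-1})$. Let $R\to\infty$.

(b) The upper bounds are clear. For the first lower bound, apply \eqref{repro} to the kernel of $X_1(z)-\sum a_iX_1(z_i)$, with one bump function centered at $z$ and vanishing at $z_0,\dots,z_j$. For the second, use the test functions in the proof of Lemma \ref{lnd}, with $\Theta=I$ and $P$ either component.

(c) By \eqref{orth}, the variables $2^{nH}(X_1(z_n)-X_1(z))$ have covariances at most $C2^{-\vartheta|n-n'|}$ in absolute value. Their Gram matrix is therefore bounded on $\ell^2(\mathbb Z)$.
\end{proof}

\begin{thebibliography}{DKN13}

\bibitem[A89]{A} {\sc Aldous, D.} (1989), {\it Probability Approximations via the Poisson Clumping Heuristic}, Springer.

\bibitem[B92]{B} {\sc Berman, S.M.} (1992), {\it Sojourns and Extremes of Stochastic Processes}, Wadsworth \& Brooks/Cole.

\bibitem[BHS21]{BHS} {\sc Bisewski, K., Hashorva, E. and Shevchenko, G.} (2021), The harmonic mean formula for random processes, arXiv:2106.11707.

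\bibitem[CC26]{CC} Capacity criteria for hitting probabilities with applications to Brownian loop soups and SLE, preprint, arXiv:2612.44545.

\bibitem[D99]{D} {\sc Dalang, R.C.} (1999), Extending martingale measure stochastic integral with applications to spatially homogeneous s.p.d.e.'s, {\it Electron. J. Probab.}, {\bf 4}, 1--29.

\bibitem[DKN13]{DKN} {\sc Dalang, R.C., Khoshnevisan, D. and Nualart, E.} (2013), Hitting probabilities for systems of non-linear stochastic heat equations in spatial dimension $k\ge1$, {\it Stoch. PDE: Anal. Comp.}, {\bf 1}, 94--151.

\bibitem[DMX17]{DMX} {\sc Dalang, R.C., Mueller, C. and Xiao, Y.} (2017), Polarity of points for Gaussian random fields, {\it Ann. Probab.}, {\bf 45}, 4700--4751.

\bibitem[DMX21]{DMX2} {\sc Dalang, R.C., Mueller, C. and Xiao, Y.} (2021), Polarity of almost all points for systems of nonlinear stochastic heat equations in the critical dimension, {\it Ann. Probab.}, {\bf 49}, 2573--2598.

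\bibitem[DNP25]{DNP} {\sc Dalang, R.C., Nualart, D. and Pu, F.} (2025), Sharp upper bounds on hitting probabilities for the solution to the stochastic heat equation on the line, arXiv:2508.11859.

\bibitem[DP20]{DP} {\sc Dalang, R.C. and Pu, F.} (2020), Optimal lower bounds on hitting probabilities for stochastic heat equations in spatial dimension $k\ge1$, {\it Electron. J. Probab.}, {\bf 25}, no.~40.

\bibitem[FP10]{FP} {\sc Fournier, N. and Printems, J.} (2010), Absolute continuity for some one-dimensional processes, {\it Bernoulli}, {\bf 16}, 343--360.

\bibitem[HLX26]{HLX} {\sc Hakiki, Y., Lee, C.Y. and Xiao, Y.} (2026), Polarity of points for Gaussian random fields in critical dimension, arXiv:2604.08129.

\bibitem[KR53]{KR} {\sc Kallianpur, G. and Robbins, H.} (1953), Ergodic property of the Brownian motion process, {\it Proc. Nat. Acad. Sci. USA}, {\bf 39}, 525--533.

\bibitem[KS99]{KS} {\sc Khoshnevisan, D. and Shi, Z.} (1999), Brownian sheet and capacity, {\it Ann. Probab.}, {\bf 27}, 1135--1159.

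\bibitem[KH03]{KH} {\sc Kohatsu-Higa, A.} (2003), Lower bounds for densities of uniformly elliptic random variables on Wiener space, {\it Probab. Theory Related Fields}, {\bf 126}, 421--457.

\bibitem[La72]{L} {\sc Landkof, N.S.} (1972), {\it Foundations of Modern Potential Theory}, Springer.

\bibitem[Ly92]{Ly} {\sc Lyons, R.} (1992), Random walks, capacity and percolation on trees, {\it Ann. Probab.}, {\bf 20}, 2043--2088.

\bibitem[MT02]{MT} {\sc Mueller, C. and Tribe, R.} (2002), Hitting properties of a random string, {\it Electron. J. Probab.}, {\bf 7}, 1--29.

\bibitem[PP95]{PP} {\sc Pemantle, R. and Peres, Y.} (1995), Galton--Watson trees with the same mean have the same polar sets, {\it Ann. Probab.}, {\bf 23}, 1102--1124.

\bibitem[P78]{Pi} {\sc Pitt, L.D.} (1978), Local times for Gaussian vector fields, {\it Indiana Univ. Math. J.}, {\bf 27}, 309--330.

\bibitem[S58]{S58} {\sc Spitzer, F.} (1958), Some theorems concerning 2-dimensional Brownian motion, {\it Trans. Amer. Math. Soc.}, {\bf 87}, 187--197.

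\bibitem[S64]{S64} {\sc Spitzer, F.} (1964), Electrostatic capacity, heat flow, and Brownian motion, {\it Z. Wahrsch. Verw. Gebiete}, {\bf 3}, 110--121.

\end{thebibliography}
\end{document}
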